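\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{EX}[THM]{Example}
\newtheorem{QUE}[THM]{Question}
\newtheorem*{THM*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}

\title[$q$-series identities via the quantum Weyl group]{$q$-series identities for all simple Lie algebras via the quantum Weyl group and the C\'ordova--Shao conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Computing the tail of a $(2,b)$-torus link in two ways gives an identity of Andrews--Gordon type.
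We prove an identity of this kind for every simple Lie algebra $\g$ and every positive word in its braid group.
It gives multisums for the tails of the $\g$ colored Jones polynomials of the $(2,b)$-torus links.
For powers of a Coxeter word prime to the Coxeter number, it equates a multisum with an infinite product.
In the simply laced case the multisum is the trace of a Kontsevich--Soibelman operator.
This proves the conjecture of C\'ordova and Shao that this trace, for the quiver of type $(A_{N-1},A_{k-1})$ with $N$ and $k$ coprime, gives the vacuum character of the $W_N(N,N+k)$ minimal model.
It also proves the analogues for types $D$ and $E$.
\end{abstract}
\maketitle

\section{Introduction}
The Rogers--Ramanujan identities equate a $q$-hypergeometric sum with an infinite product.
Andrews extended them to all odd moduli.
We write $(x;q)_n=\prod_{j=0}^{n-1}(1-xq^j)$, $(q)_n=(q;q)_n$ and $(x,y,\dots;q)_n=(x;q)_n(y;q)_n\cdots$.

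\begin{THM}[An Andrews--Gordon identity~\cite{Andrews}]
For $m\geq 1$,
\[
(q,q^{2m},q^{2m+1};q^{2m+1})_\infty
=(q)_\infty\sum_{k_1\geq\dots\geq k_{m-1}\geq k_m=0}\ \prod_{j=1}^{m-1}\frac{q^{k_j(k_j+1)}}{(q)_{k_j-k_{j+1}}}.
\]
\end{THM}

Armond and Dasbach~\cite{AD} obtained the two sides as two expressions for the tail of the colored Jones polynomial of the $(2,2m+1)$-torus knot.
Hajij~\cite{Hajij} treated the $(2,2m)$-torus link, and Yuasa~\cite{Yuasa} carried the method over to $\mathfrak{sl}_3$.
For torus knots, the theta function side is known in greater generality.
Garoufalidis and Vuong~\cite{GV} computed it in rank two.
Kanade~\cite{Kanade} showed that limits of the one-row $\mathfrak{sl}_N$ invariants are characters of $W_N$ minimal models, and asked whether knot theory can supply sum sides for them.
By other methods, sum sides for characters of $W_N(N,N+k)$ were found for $N=3$ in~\cite{ASW,Warnaar}, and for one module for each coprime pair $(N,k)$ by Huang, Lau and Ono~\cite{HLO}.

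Physics predicts a sum side that is uniform in the Lie algebra.
Let $\g$ be simply laced of rank $r$ and Coxeter number $h$.
Cecotti, Neitzke and Vafa~\cite{CNV} attached to the pair $(\g,A_{k-1})$ a quiver, and studied traces of its Kontsevich--Soibelman operator $\mathcal{O}$, which is a product of quantum dilogarithms~\cite{KS}.
C\'ordova and Shao~\cite{CS} conjectured that for $\g=\mathfrak{sl}_N$ and $\gcd(h,k)=1$ the series $(q)_\infty^{r(k-1)}\Tr\mathcal{O}$ is the vacuum character of the minimal model $W_\g(h,h+k)$.
For the corresponding prediction in types $D$ and $E$, see~\cite{SXY}.
The case of $\mathfrak{sl}_2$ is known~\cite{JM}.
As far as we know, the general case has remained open, including the convergence of the trace.

In this paper we prove one identity that gives both the tails and this conjecture.
Let $\g$ be any simple Lie algebra, with simple roots $\alpha_1,\dots,\alpha_r$.
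Normalize the short roots by $(\alpha,\alpha)=2$.
Put $v=q^{1/2}$, $d_\alpha=(\alpha,\alpha)/2$, $q_\alpha=q^{d_\alpha}$ and $v_\alpha=v^{d_\alpha}$.
We write $d_i,q_i,v_i$ when $\alpha=\alpha_i$.

Let $\bi=(i_1,\dots,i_\ell)$ be a word in the letters $1,\dots,r$.
A \emph{chord} is a pair $\sigma=(j,j')$ with $j<j'$ and $i_j=i_{j'}$.
We put $\alpha_\sigma=\alpha_{i_j}$, $q_\sigma=q_{i_j}$, $v_\sigma=v_{i_j}$ and $\gamma_\sigma=\varepsilon_{j'}-\varepsilon_j$, where the $\varepsilon_j$ are the standard basis of $\Z^\ell$.
Chords are ordered lexicographically.
For $\sigma\neq\tau$ put
\[
\sigma\cdot\tau=
\begin{cases}
(\alpha_\sigma,\alpha_\tau)&\text{if the four endpoints are distinct and alternate,}\\
\frac12(\alpha_\sigma,\alpha_\tau)&\text{if $\sigma$ and $\tau$ share an endpoint,}\\
0&\text{otherwise.}
\end{cases}
\]
For $p\in\Z^\ell$ define the finite sum
\begin{equation}\label{S}
S_\bi(p)=\sum_{\substack{n_\sigma\geq0\\ \sum n_\sigma\gamma_\sigma=p}}
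v^{-\sum_{\sigma<\tau}(\sigma\cdot\tau)n_\sigma n_\tau}
\prod_\sigma\frac{(-v_\sigma)^{n_\sigma}}{(q_\sigma)_{n_\sigma}}.
\end{equation}
Let $T_\bi=T_{i_1}\cdots T_{i_\ell}$ be the corresponding element of the quantum Weyl group.
It acts on the zero weight space $V_\lambda[0]$ of each irreducible module of the quantum group.

\begin{THM*}[Theorem~\ref{main} with $\mu=0$]
For every $\g$ and every word $\bi$,
\[
\sum_{\lambda\ \mathrm{dominant}}q^{|\lambda|^2/2}\prod_{\alpha>0}\bigl(1-q^{(\lambda+\rho,\alpha)}\bigr)\tr\bigl(T_\bi|V_\lambda[0]\bigr)
=\prod_{j=1}^\ell(q_{i_j})_\infty\sum_{p\in\Z^\ell}S_\bi(p)^2,
\]
and both sides converge $q$-adically.
\end{THM*}

If $\bi$ consists of $b-2$ copies of a reduced word for the longest element, this series is the tail of the $(2,b)$-torus link (Theorem~\ref{tail}).
If $\bi=(1,\dots,r)^k$ and $\gcd(h,k)=1$, it is an infinite product, for every $\g$ (Theorem~\ref{product}).
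In the simply laced case we obtain the following.

\begin{THM*}[Theorem~\ref{CSthm}]
Let $\g$ be simply laced with exponents $e_1,\dots,e_r$, let $\gcd(h,k)=1$, and let $\bi=(1,\dots,r)^k$.
For the quiver of type $(\g,A_{k-1})$,
\[
(q)_\infty^{r(k-1)}\Tr\mathcal{O}=(q)_\infty^{r(k-1)}\sum_pS_\bi(p)^2
=\prod_{i=1}^r\prod_{j=1}^{k-1}\frac{1}{(q^{e_i+j};q^{h+k})_\infty}.
\]
\end{THM*}

The product is the vacuum character of $W_\g(h,h+k)$, so this is the conjectured identity.
We also compute $\Tr\mathcal{O}$, with its flavor variables, for all $k$ and for the quiver of any word that contains every letter.
Unlike the sums in~\cite{Warnaar,HLO}, the sum (\ref{S}) has signs, and it must be evaluated before summing over $p$.

As in~\cite{Hajij,Yuasa}, the proof evaluates one quantity in two ways and lets the color grow.
Our quantity is a matrix coefficient of $T_\bi$ on $V_\Lambda\otimes V_{\Lambda'}^*$.
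The limit of these modules comes from Lusztig's work on the modified quantum group~\cite{Lusztig}, and the limit of a single factor is Kashiwara's $q$-boson module~\cite{Kashiwara}.
The behavior of intertwiners for large $\Lambda$ is familiar from~\cite{EV}.

The paper is arranged in the following way.
Section~2 collects the facts about quantum groups that we need.
Section~3 contains the two evaluations.
In section~4 we compare them and derive the product formulas and the tails.
In section~5 we identify the multisum with the trace of the Kontsevich--Soibelman operator.

\section{The quantum Weyl group and some formulas}
We work over the field of series $\sum c_xv^x$ with real coefficients and rational exponents, having finitely many terms below any bound.
The least exponent is denoted by $\val$, and all limits refer to this valuation.
A series is positive if its first coefficient is positive.
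Positive series have square roots.
A \emph{Euclidean space} is a finite-dimensional space with a positive definite symmetric form.
For a map $A$ between Euclidean spaces, $\val A$ is the least valuation of its entries in orthonormal bases.
This does not depend on the bases, because the entries of an orthogonal matrix have valuation at least $0$.
We have $\val AB\geq\val A+\val B$ and $\val\tr A\geq\val A$.

Let $P$, $P_+$, $Q$ and $W$ be the weight lattice, the dominant weights, the root lattice and the Weyl group.
The \emph{$i$-weight} of a vector of weight $\nu$ is $(\alpha_i,\nu)/d_i$.
We use generators $E_i,F_i,K_i^{\pm1/2}$ of the quantum group, where $K_i^{1/2}$ acts on weight $\nu$ by $v^{(\alpha_i,\nu)/2}$, and
\[
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{v_i-v_i^{-1}},\qquad
\Delta(X)=X\otimes K_i^{-1/2}+K_i^{1/2}\otimes X\quad(X=E_i,F_i).
\]
The irreducible module $V_\lambda$ is Euclidean, with orthogonal weight spaces $V_\lambda[\nu]$ and $E_i^*=F_i$.
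Indeed, the form is positive definite for every real $0<v<1$; see~\cite[Chapter~2]{NT}.
Tensor products have the same properties.
Let $\kappa$ act on weight $\nu$ by $\kappa(\nu)=v^{-(2\rho,\nu)}$, and put
\begin{gather*}
C(\lambda)=(\lambda,\lambda+2\rho),\qquad
\Pi(\lambda)=\prod_{\alpha>0}\bigl(1-q^{(\lambda+\rho,\alpha)}\bigr),\\
\dim_qV_\lambda=\tr(\kappa|V_\lambda)=\kappa(\lambda)\,\Pi(\lambda)/\Pi(0).
\end{gather*}

The next lemma records standard properties of the $R$-matrix.
It combines $R^*=R_{21}$ with the formula for the double braiding; see~\cite[Chapter~2]{NT}.

\begin{LEM}[Properties of the braiding]\label{braiding}
There is a module isomorphism $R\colon V_{\lambda'}\otimes V_\lambda\to V_\lambda\otimes V_{\lambda'}$ with the following properties.
\begin{enumerate}
\item $R(u\otimes x)=v^{-(\lambda',\mu)}x\otimes u$ if $u$ is a highest weight vector and $x\in V_\lambda[\mu]$.
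\item $R^*R$ acts on the $V_\nu$-isotypic component by $v^{C(\lambda)+C(\lambda')-C(\nu)}$.
\end{enumerate}
\end{LEM}

An \emph{$i$-string} is an orthonormal system of weight vectors $x_0,\dots,x_a$ such that $E_ix_0=0$, the vector $x_m$ has $i$-weight $a-2m$, and
\begin{equation}\label{string}
(1-q_i)F_ix_m=v_i^{(1-a)/2}\sqrt{(1-q_i^{m+1})(1-q_i^{a-m})}\;x_{m+1}.
\end{equation}
For each $i$, every Euclidean module has an orthonormal basis made of $i$-strings.

\begin{DEF}[The quantum Weyl group~\cite{KR,LS,Lusztig}]
The operator $T_i$ acts on each $i$-string by
\[
T_ix_m=(-1)^mv_i^{m(a-m)+a/2}x_{a-m}.
\]
\end{DEF}

The operator $T_i$ commutes with module maps, sends weight $\nu$ to weight $s_i\nu$, and has $\val T_i\geq0$.
On vectors of $i$-weight $n$,
\begin{equation}\label{TE}
T_iE_i=-v_i^{-n-1}F_iT_i,\qquad T_iF_i=-v_i^{n-1}E_iT_i.
\end{equation}

\begin{LEM}[Properties of the $T_i$]\label{Tprop}\
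\begin{enumerate}
\item The $T_i$ satisfy the braid relations of $W$.
\item $T_i(x\otimes y)=T_ix\otimes T_iy$ if $F_ix=0$.
\item For the longest element $w_0$, the operator $T_{w_0}^2$ acts on $V_\lambda[\mu]$ by the scalar $\pm v^{C(\lambda)-|\mu|^2}$.
\end{enumerate}
\end{LEM}

\begin{proof}
These facts are known, and we only match conventions.
The generators of~\cite{Lusztig} are $E_iK_i^{1/2}$ and $K_i^{-1/2}F_i$.
His operator $T''_{i,1}$ equals $(-v_i)^nT_i$ on $i$-weight $n$.
Thus $T''_{i,1}=\chi T_i\chi^{-1}$ for all $i$, where $\chi$ is scalar on each weight space and $\chi(\nu-\alpha_i)=-v_i\chi(\nu)$.
So (1) and (2) follow from~\cite[39.4.3 and 5.3.4]{Lusztig}.

Let $\alpha_j=-w_0\alpha_i$.
Conjugation by $T_{w_0s_i}$ takes $E_i,F_i$ to $E_j,F_j$.
Together with (\ref{TE}), this gives $T_{w_0}^2E_i=v^{|\mu|^2-|\mu+\alpha_i|^2}E_iT_{w_0}^2$ on weight $\mu$.
Hence $v^{|\mu|^2}T_{w_0}^2$ is one scalar on all of $V_\lambda$.
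Follow the highest weight vector down a reduced word and back up the reversed word.
This shows that $T_{w_0}^2$ multiplies it by $\pm v^{(\lambda,2\rho)}$, and (3) follows.
\end{proof}

\section{Two evaluations of a matrix coefficient}
Fix a word $\bi$, put $w=s_{i_1}\cdots s_{i_\ell}$, and fix $\mu\in P$ with $w\mu=\mu$.

\begin{DEF}
We put
\[
I_\bi(\mu)=\sum_{\lambda\in P_+}v^{|\lambda|^2-|\mu|^2}\,\Pi(\lambda)\tr\bigl(T_\bi|V_\lambda[\mu]\bigr).
\]
Let $f(\mu)\in\Z^\ell$ be the vector with entries $f_j(\mu)=(\alpha_{i_j},s_{i_{j+1}}\cdots s_{i_\ell}\mu)/d_{i_j}$.
\end{DEF}

The series converges because $\val T_\bi\geq0$.

For a large integer $M$, put $\Lambda'=M\rho$ and $\Lambda=M\rho+\mu$.
Let $u$ and $u'$ be unit highest weight vectors of $V=V_\Lambda$ and $V'=V_{\Lambda'}$.
On $H=\Hom(V',V)=V\otimes V'^*$ the action is
\begin{equation}\label{adj}
\begin{aligned}
E_i\cdot A&=E_iAK_i^{1/2}-v_i^{-1}K_i^{1/2}AE_i,\\
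F_i\cdot A&=F_iAK_i^{1/2}-v_iK_i^{1/2}AF_i.
\end{aligned}
\end{equation}
Since $\kappa F_i=q_iF_i\kappa$, these two operators are adjoint for the positive definite form $(A,B)=\tr(A^*B\kappa)$.
For $x\in V$ and $y\in V'[\nu]$, put $x\boxtimes y=\kappa(\nu)^{-1/2}xy^*\in H$.
Then $(x\boxtimes y,x'\boxtimes y')=(x,x')(y,y')$.
We compute the limit of
\[
Z_M=(\xi,T_\bi\,\xi),\qquad\xi=u\boxtimes u'\in H[\mu].
\]

The first evaluation decomposes $H$ into irreducible modules.
Its two ingredients are the value of a $\theta$-graph and a twist coefficient.

\begin{PROP}\label{first}
$\lim_{M\to\infty}Z_M=I_\bi(\mu)$.
\end{PROP}

\begin{proof}
Write $\pi_\nu$ for the orthogonal projection to the $V_\nu$-isotypic component of any module.
Fix $\lambda$.
Choose isometric module embeddings $\varphi_a\colon V\to V_\lambda\otimes V'$ whose images are orthogonal and span the image of $\pi_\Lambda$.
The maps
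\[
\psi_a\colon V_\lambda\to H,\qquad\psi_a(x)=\varphi_a^*(x\otimes\,\cdot\,),
\]
form a basis of the module maps from $V_\lambda$ to $H$.
By Schur's lemma, $\psi_b^*\psi_a$ is a scalar.
Moreover
\[
\tr(\psi_b^*\psi_a\kappa)=\tr\bigl(\varphi_b\varphi_a^*(\kappa\otimes\kappa)\bigr)=\delta_{ab}\dim_qV.
\]
So the maps $\iota_a=(\dim_qV_\lambda/\dim_qV)^{1/2}\psi_a$ are isometries with orthogonal images.
Since $T_\bi$ commutes with module maps,
\[
Z_M=\sum_\lambda\tr\bigl(D_\lambda T_\bi|V_\lambda[\mu]\bigr),\qquad D_\lambda=\sum_a(\iota_a^*\xi)(\iota_a^*\xi)^*.
\]
For $x\in V_\lambda[\mu]$ we have $(\psi_a(x),\xi)=\kappa(\Lambda')^{1/2}(x\otimes u',\varphi_au)$.
The vectors $\varphi_au$ form an orthonormal basis of the weight $\Lambda$ part of the image of $\pi_\Lambda$.
Therefore
\[
(x,D_\lambda x)=\kappa(\Lambda')\frac{\dim_qV_\lambda}{\dim_qV}\,\|\pi_\Lambda(x\otimes u')\|^2.
\]
Lemma~\ref{braiding} and $C(\Lambda)=C(\Lambda')+C(\mu)+2(\Lambda',\mu)$ give, for every $\nu$,
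\begin{equation}\label{twist}
\|\pi_\nu(x\otimes u')\|^2=v^{C(\lambda)-C(\mu)+C(\Lambda)-C(\nu)}\,\|\pi_\nu(u'\otimes x)\|^2.
\end{equation}
Let $G_{\lambda,\nu}$ be the symmetric operator on $V_\lambda[\mu]$ with $(x,G_{\lambda,\nu}x)=\|\pi_\nu(u'\otimes x)\|^2$.
Then $\val G_{\lambda,\nu}\geq0$ and $\sum_\nu G_{\lambda,\nu}=1$.
The case $\nu=\Lambda$ of (\ref{twist}) yields
\begin{equation}\label{density}
D_\lambda=v^{|\lambda|^2-|\mu|^2}\,\frac{\Pi(\lambda)}{\Pi(\Lambda)}\,G_{\lambda,\Lambda}.
\end{equation}

Now suppose $\nu\neq\Lambda$ and $G_{\lambda,\nu}\neq0$.
Then $\nu-\Lambda$ is a nonzero sum of simple roots, so
\[
C(\nu)-C(\Lambda)=(\nu-\Lambda,\nu+\Lambda+2\rho)\geq\min_i(\alpha_i,\Lambda).
\]
The left-hand side of (\ref{twist}) is at most $\|x\|^2$.
By the Cauchy--Schwarz inequality,
\[
\val G_{\lambda,\nu}\geq\min_i(\alpha_i,\Lambda)+C(\mu)-C(\lambda).
\]
Hence $G_{\lambda,\Lambda}\to1$ for each fixed $\lambda$.
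Also $\Pi(\Lambda)\to1$.
By (\ref{density}), $\val D_\lambda\geq|\lambda|^2-|\mu|^2$ for all $M$, so we may take the limit term by term.
\end{proof}

The second evaluation applies the $T_i$ one at a time.
For $0\leq m,m'\leq a$, put
\[
\theta_a(m,m')=(-1)^mv_i^{mm'+(m+m')/2}\sqrt{\frac{(q_i)_{a-m}(q_i)_{a-m'}}{(q_i)_m(q_i)_{m'}}}.
\]
For $p\in\Z$, define $\Theta_i^{(p)}$ on each $i$-string of $V$ or $V'$ by $\Theta_i^{(p)}x_m=\theta_a(m,m+p)x_{m+p}$.
This is understood to be $0$ unless $0\leq m+p\leq a$.
Clearly
\begin{equation}\label{bound}
\val\Theta_i^{(p)}\geq|p|/2.
\end{equation}
We put $1/(q)_t=0$ for $t<0$.

\begin{LEM}\label{factor}
Let $x\in V$ and $y\in V'$ be weight vectors.
If $x$ has $i$-weight $n_0$ and $x\boxtimes y$ has $i$-weight $n$, then
\[
T_i(x\boxtimes y)=\sum_{p\in\Z}\frac{1}{(q_i)_{n_0-p}}\,\Theta_i^{(p)}x\boxtimes\Theta_i^{(p-n)}y.
\]
\end{LEM}

\begin{proof}
We drop the index $i$, also from $q_i$ and $v_i$.
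Take strings $x_0,\dots,x_a$ in $V$ and $y_0,\dots,y_b$ in $V'$.
The vectors $A_{m,l}=x_m\boxtimes y_l$ are an orthonormal basis of a module $H_0$ over $E,F,K$.
The right-hand side of the lemma defines the operator
\[
T'A_{m,l}=\sum_{t\geq0}\frac{\theta_a(m,m')\,\theta_b(l,l')}{(q)_t}A_{m',l'},\qquad m'=a-m-t,\quad l'=b-l-t.
\]
Put $\delta=(a-b)/2$ and $\bar E=(1-q)v^{-1/2}E$.
By (\ref{string}) and (\ref{adj}),
\begin{align*}
\bar EA_{m,l}={}&v^{-\delta-l}\sqrt{(1-q^m)(1-q^{a-m+1})}\,A_{m-1,l}\\
&-v^{\delta-m}\sqrt{(1-q^{l+1})(1-q^{b-l})}\,A_{m,l+1}.
\end{align*}

Suppose that $A_{m,l}$ has $i$-weight $n$ and $A_{m',l'}$ has $i$-weight $-n-2$.
Then $t=b-l-l'$ equals $a-m-m'+1$, and $-n-1=m-m'-l+l'$.
With $Y=\theta_a(m,m')\theta_b(l,l')/(q)_t$, substitution gives
\begin{align*}
(T'\bar EA_{m,l},A_{m',l'})&=-Yv^{-\delta-l-m'-\frac12}\bigl\{(1-q^m)(1-q^{m'+t})-q^{m'}(1-q^t)\bigr\},\\
(T'A_{m,l},\bar EA_{m',l'})&=Yv^{-\delta-l'-m-\frac12}\bigl\{(1-q^{m'})(1-q^{m+t})-q^{m}(1-q^t)\bigr\}.
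\end{align*}
Both braces equal $1-q^m-q^{m'}+q^{m+m'+t}$.
Hence $T'E=-v^{-n-1}FT'$ on $i$-weight $n$.
By (\ref{TE}), $T^{-1}T'$ preserves weights and commutes with $E$.
It is thus a highest weight vector of weight zero in the finite-dimensional module $\operatorname{End}H_0$, and so it is a module endomorphism.

The vector $A_{a,b}$ generates $H_0$, because it is the tensor product of a lowest and a highest weight vector.
The vectors $(-1)^jv^{j}y_{b-j}^*$ are proportional to a string of $V'^*$.
Hence Lemma~\ref{Tprop}(2) gives
\[
TA_{a,b}=(-1)^{a+b}v^{(a+b)/2}A_{0,0}=T'A_{a,b}.
\]
Therefore $T=T'$.
\end{proof}

\begin{LEM}\label{chords}
For every $p\in\Z^\ell$,
\[
\lim_{M\to\infty}\bigl(u,\Theta_{i_1}^{(p_1)}\cdots\Theta_{i_\ell}^{(p_\ell)}u\bigr)=S_\bi(p)\prod_{j=1}^\ell(q_{i_j})_\infty.
\]
The same holds for $u'$.
In particular, $\val S_\bi(p)\geq\frac12\sum_j|p_j|$.
\end{LEM}

\begin{proof}
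The only weights that occur below are $\Lambda-\gamma$, with $\gamma$ in a finite set independent of $M$.
Write $A\approx B$ if $\val(A-B)\to\infty$ on these weight spaces.
For a string vector $x_m$ of such a weight, $m$ is bounded and $a\to\infty$, uniformly.
Put $b_i^+=(1-q_i)v_i^{-1/2}F_iK_i^{1/2}$ and $b_i^-=(b_i^+)^*$.
Then
\[
b_i^+x_m=v_i^{-m}\sqrt{(1-q_i^{m+1})(1-q_i^{a-m})}\;x_{m+1},
\]
so $\val b_i^\pm$ is bounded below on these weight spaces.
We also have
\begin{equation}\label{boson}
b_i^-b_j^+-v^{-(\alpha_i,\alpha_j)}b_j^+b_i^-=\delta_{ij}(1-q_i)(1-K_i^2)\approx\delta_{ij}(1-q_i).
\end{equation}

We claim that for each integer $z$,
\begin{equation}\label{normal}
\Theta_i^{(z)}\approx(q_i)_\infty\,v_i^{z^2/2}\sum_{t-s=z}\frac{(b_i^+)^t(-b_i^-)^s}{(q_i)_t(q_i)_s}.
\end{equation}
Drop the index $i$, and put $m'=m+z$ and $j=m-s$.
The coefficient of $x_{m'}$ in the image of $x_m$ under the sum tends to
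\[
(-1)^mv^{-\binom m2-\binom{m'}2}\sqrt{(q)_m(q)_{m'}}\,\sum_j\frac{(-1)^jq^{\binom j2}}{(q)_j(q)_{m-j}(q)_{m'-j}}.
\]
The last sum equals $q^{mm'}/((q)_m(q)_{m'})$.
This follows by taking the coefficient of $x^m$ in $(x;q)_{m'}/(x;q)_\infty=1/(xq^{m'};q)_\infty$.
Since
\[
\frac{z^2}2+2mm'-\binom m2-\binom{m'}2=mm'+\frac{m+m'}2,
\]
we obtain (\ref{normal}).

Substitute (\ref{normal}) for each factor.
We must evaluate the product of the blocks $(b_{i_j}^+)^{t_j}(b_{i_j}^-)^{s_j}$ between $u$ and $u$.
Use (\ref{boson}) to move each $b^-$ to the right, where it kills $u$.
In the limit we get a sum over the matchings that join each $b_i^-$ to a $b_i^+$ on its right and use every operator.
An arc with letter $i$ has weight $1-q_i$.
A crossing of arcs with letters $i$ and $i'$ has weight $v^{-(\alpha_i,\alpha_{i'})}$.

Fix the number $n_\sigma$ of arcs from block $j$ to block $j'$ for each chord $\sigma=(j,j')$.
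Then $s_j$ is the sum of the $n_\sigma$ with left endpoint $j$, and $t_j$ is the sum of those with right endpoint $j$.
So $p=\sum n_\sigma\gamma_\sigma$.
Arcs whose chords have alternating endpoints always cross.
All other crossings are between two arcs that start in the same block or end in the same block.
To specify the matching, we choose the order of the chords at the $s_j$ starting points and at the $t_j$ end points of each block, and then a bijection of $n_\sigma$ points for each $\sigma$.
The remaining crossings are the inversions of these choices, measured from the nested arrangement.
They contribute
\[
\prod_j\frac{\{s_j\}!}{\prod_{\sigma=(j,*)}\{n_\sigma\}!}\cdot\frac{\{t_j\}!}{\prod_{\sigma=(*,j)}\{n_\sigma\}!}\ \prod_\sigma\{n_\sigma\}!
=\frac{\prod_j\{s_j\}!\,\{t_j\}!}{\prod_\sigma\{n_\sigma\}!},
\]
where $\{n\}!=q_i^{-\binom n2}(q_i)_n/(1-q_i)^n$ for the relevant letter $i$.

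The powers of $1-q_i$ cancel, and so do the factors $(q_{i_j})_{s_j}(q_{i_j})_{t_j}$.
Each chord is left with $(-1)^{n_\sigma}v_\sigma^{n_\sigma(n_\sigma-1)}/(q_\sigma)_{n_\sigma}$.
Block $j$ is left with $(q_{i_j})_\infty$ and the power of $v_{i_j}$ with exponent
\[
\tfrac12(t_j-s_j)^2-t_j(t_j-1)-s_j(s_j-1)=(s_j+t_j)-\tfrac12(s_j+t_j)^2.
\]
Here $s_j+t_j$ is the sum of $n_\sigma$ over the chords having $j$ as an endpoint.
Expanding the squares gives the summand of (\ref{S}).
The last assertion follows from (\ref{bound}).
\end{proof}

\section{The $q$-series identities and the tails of $T(2,b)$}
We now compare the two evaluations.

\begin{THM}\label{main}
Let $\g$ be a simple Lie algebra, let $\bi$ be a word, and let $\mu\in P$ be fixed by $s_{i_1}\cdots s_{i_\ell}$.
Then
\[
I_\bi(\mu)=\prod_{j=1}^\ell(q_{i_j})_\infty\sum_{p\in\Z^\ell}S_\bi(p)\,S_\bi(p-f(\mu)),
\]
and the sum converges $q$-adically.
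\end{THM}

\begin{proof}
Put $p'=p-f(\mu)$.
Applying Lemma~\ref{factor} $\ell$ times gives
\[
Z_M=\sum_{p\in\Z^\ell}
\frac{\bigl(u,\Theta_{i_1}^{(p_1)}\cdots\Theta_{i_\ell}^{(p_\ell)}u\bigr)\bigl(u',\Theta_{i_1}^{(p'_1)}\cdots\Theta_{i_\ell}^{(p'_\ell)}u'\bigr)}{\prod_j(q_{i_j})_{M_j}},
\]
where $M_j=(\alpha_{i_j},\Lambda-\sum_{j'>j}p_{j'}\alpha_{i_{j'}})/d_{i_j}-p_j$.
For fixed $p$, each $M_j$ tends to infinity with $M$.
By (\ref{bound}), the term indexed by $p$ has valuation at least $\frac12\sum|p_j|$ for all $M$.
So we may take the limit term by term.
Lemma~\ref{chords} and Proposition~\ref{first} finish the proof.
\end{proof}

In particular, $\sum_pS_\bi(p)^2$ depends only on the conjugacy class of the braid $\bi$.

For a root of a power of the full twist, the left-hand side involves only classical characters.
Let $\bar V_\lambda$ be the irreducible $\g$-module.
Lusztig's operators preserve an integral form of $V_\lambda$.
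At $v=1$ they become lifts $\dot s_i$ of the $s_i$ to the simply connected group.
Put $\dot w=\dot s_{i_1}\cdots\dot s_{i_\ell}$.

\begin{LEM}\label{periodic}
If $T_\bi^{\,d}=T_{w_0}^{2k}$ with $d\geq1$, then
\[
\tr\bigl(T_\bi|V_\lambda[\mu]\bigr)=v^{k(C(\lambda)-|\mu|^2)/d}\tr\bigl(\dot w|\bar V_\lambda[\mu]\bigr).
\]
\end{LEM}

\begin{proof}
By Lemma~\ref{Tprop}(3), $v^{-k(C(\lambda)-|\mu|^2)/d}T_\bi$ has finite order on $V_\lambda[\mu]$.
Its trace is a sum of roots of unity, so it is constant and can be computed at $v=1$.
Conjugation by $\chi$ does not change the trace.
\end{proof}

The braid group satisfies $(T_1\cdots T_r)^h=T_{w_0}^2$~\cite{BS}.
So the lemma applies to $\bi=(1,\dots,r)^k$ with $d=h$.
Writing $\dot c=\dot s_1\cdots\dot s_r$, we get
\begin{equation}\label{coxeter}
I_\bi(\mu)=\Pi(0)\sum_{\lambda\in P_+}q^{\frac{h+k}{2h}(C(\lambda)-|\mu|^2)}\dim_qV_\lambda\,\tr\bigl(\dot c^{\,k}|\bar V_\lambda[\mu]\bigr).
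\end{equation}

\begin{THM}\label{product}
Let $\g$ be a simple Lie algebra, and let $k\geq1$ be prime to $h$.
Put $n=h+k$ and $\bi=(1,\dots,r)^k$.
Then
\[
\sum_{p}S_\bi(p)^2=\prod_{i=1}^r\frac{(q_i^n;q_i^n)_\infty}{(q_i;q_i)_\infty^k}\ \prod_{\alpha>0}\bigl(q^{(\alpha,\rho)},\,q_\alpha^nq^{-(\alpha,\rho)};\,q_\alpha^n\bigr)_\infty.
\]
\end{THM}

\begin{proof}
The group $W$ acts on $\bar V_\lambda[0]$, and its characters are rational.
Hence $\dot c^{\,k}$ and $\dot c$ have the same trace there.
A Coxeter element fixes no nonzero weight, so this trace is $\tr(\dot c|\bar V_\lambda)$.
The points $x=y\rho+h\gamma$ with $y\in W$ and $\gamma\in Q$ are distinct and regular.
Let $\mathcal{X}$ be the set of these points, and put $\sgn x=\sgn y$.
By Kostant's theorem~\cite{Kostant}, $\tr(\dot c|\bar V_\lambda)$ equals $\sgn(\lambda+\rho)$ if $\lambda+\rho\in\mathcal{X}$, and is $0$ otherwise.
The Weyl denominator formula gives
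\[
v^{|\lambda|^2}\Pi(\lambda)=\sum_{y\in W}\sgn(y)\,v^{|y(\lambda+\rho)-\rho|^2}.
\]
By Lemma~\ref{periodic}, therefore,
\[
I_\bi(0)=\sum_{x\in\mathcal{X}}\sgn(x)\,q^{n(|x|^2-|\rho|^2)/2h-(x-\rho,\rho)}.
\]
Macdonald's identity~\cite{Macdonald}, for the affine root system whose translation lattice is $Q$, states that
\[
\sum_{x\in\mathcal{X}}\sgn(x)\,t^{(|x|^2-|\rho|^2)/2h}e^{x-\rho}
=\prod_{i=1}^r(t^{d_i};t^{d_i})_\infty\prod_{\alpha>0}(e^{-\alpha},t^{d_\alpha}e^\alpha;t^{d_\alpha})_\infty.
\]
Put $t=q^n$ and $e^{-\alpha}=q^{(\alpha,\rho)}$, and apply Theorem~\ref{main}.
\end{proof}

\begin{EX}
For $\mathfrak{sl}_2$ and $k=3$ there are three chords.
The inner sum (\ref{S}) is evaluated by the summation used for (\ref{normal}), and we get
\[
\sum_{a,b\geq0}\frac{q^{ab+a+b}}{(q)_a^2(q)_b^2}=\frac1{(q)_\infty^2\,(q^2,q^3;q^5)_\infty}.
\]
For type $B_2$ and $k=3$ there are six chords, and
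\[
\sum_pS_\bi(p)^2=\frac{1}{(q)_\infty^2\,(q^2;q^2)_\infty^2\,(q^2,q^5;q^7)_\infty\,(q^6,q^8;q^{14})_\infty}.
\]
Direct expansion of either side of the second identity gives $1+2q+8q^2+16q^3+\cdots$.
\end{EX}

For $\g=\mathfrak{sl}_N$, the series $I_\bi(0)$ in Theorem~\ref{product} is the limit of the one-row invariants of the torus knot $T(N,N+k)$, up to normalization~\cite{Kanade}.
So Theorem~\ref{product} supplies a sum side for that limit.
The same method covers the links $T(2,b)$ for every $\g$.
Let $J^\g_\Omega$ be the colored Jones polynomial with all components colored by $V_\Omega$, normalized to be $1$ on the unknot.
The handedness of $T(2,b)$ is fixed by formula (\ref{RJ}) below.

\begin{THM}\label{tail}
Let $\Omega$ be a regular dominant weight with $-w_0\Omega=\Omega$, for example $\Omega=\rho$.
Let $b\geq2$, and let $\bi$ consist of $b-2$ copies of a reduced word for $w_0$.
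After multiplication by a sign and a power of $q$, the polynomial $J^\g_{M\Omega}(T(2,b))$ converges, as $M\to\infty$, to
\[
I_\bi(0)=\prod_{\alpha>0}(q_\alpha)_\infty^{b-2}\sum_pS_\bi(p)^2.
\]
\end{THM}

\begin{proof}
Put $\bar V=\bar V_{M\Omega}$.
Let $m_\lambda$ be the trace of the $b$-th power of the flip on $\Hom_\g(\bar V\otimes\bar V,\bar V_\lambda)$.
By~\cite{RJ}, up to a power of $q$,
\begin{equation}\label{RJ}
J^\g_{M\Omega}(T(2,b))=\frac{\Pi(0)}{\Pi(M\Omega)}\sum_\lambda m_\lambda\,q^{bC(\lambda)/4}\dim_qV_\lambda.
\end{equation}
Let $u_+$ be a highest weight vector of $\bar V$, and put $u_-=\dot w_0u_+$.
The map $\varphi\mapsto\varphi(u_+\otimes u_-)$ embeds $\Hom_\g(\bar V\otimes\bar V,\bar V_\lambda)$ in $\bar V_\lambda[0]$.
Since $\Omega$ is regular, it is onto for large $M$~\cite{PRV}.
We have $\dot w_0u_-=\epsilon u_+$ for a sign $\epsilon$ independent of $\lambda$.
So the flip corresponds to $\epsilon\dot w_0$, and $m_\lambda=\epsilon^b\tr(w_0^b|\bar V_\lambda[0])$ for large $M$.
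The $m_\lambda$ are integers, so the term of (\ref{RJ}) indexed by $\lambda$ has valuation at least $|\lambda|^2$ for all $M$.
Take the limit term by term.
Then apply Lemma~\ref{periodic} with $d=2$ and $k=b-2$, and Theorem~\ref{main}.
\end{proof}

\section{The trace of the Kontsevich--Soibelman operator}
In this section $\g$ is simply laced and every letter occurs in $\bi$.
Let $\Gamma\subset\Z^\ell$ be the lattice of vectors $p$ with $\sum_jp_j\alpha_{i_j}=0$.
A \emph{brick} is a vector $\gamma_\sigma$, where $\sigma$ joins consecutive occurrences of a letter.
The bricks form a basis of $\Gamma$.
Define a skew form by
\[
\langle\varepsilon_j,\varepsilon_{j'}\rangle=\tfrac12\sgn(j-j')\,(\alpha_{i_j},\alpha_{i_{j'}}).
\]
Checking the relative positions of two chords gives
\begin{equation}\label{skew}
\langle\gamma_\sigma,\gamma_\tau\rangle=-\sigma\cdot\tau\qquad(\sigma<\tau).
\end{equation}
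The quiver $\mathcal{Q}_\bi$ has the bricks as vertices, with $\langle\gamma,\gamma'\rangle$ arrows from $\gamma$ to $\gamma'$ when this number is positive.

For $\bi=(1,\dots,r)^k$, the vertices are the pairs $(i,t)$ with $1\leq t<k$.
The arrows are $(i,t+1)\to(i,t)$, together with $(i,t)\to(i',t)$ and $(i',t)\to(i,t+1)$ for adjacent nodes $i<i'$.
This is the triangle product of the Dynkin quivers of $\g$ and $A_{k-1}$.
It is the \emph{quiver of type $(\g,A_{k-1})$} of~\cite{CNV}.

We recall the definition of $\mathcal{O}$.
Let $X_\gamma X_{\gamma'}=v^{\langle\gamma,\gamma'\rangle}X_{\gamma+\gamma'}$, and let $\mathbb{E}(x)=\sum_{n\geq0}(-vx)^n/(q)_n$.
The \emph{mutation} of a basis of $\Gamma$ at its member $\gamma$ replaces $\gamma$ by $-\gamma$, and each other member $\gamma'$ by $\gamma'+\max(\langle\gamma',\gamma\rangle,0)\gamma$.
Start with the bricks, and mutate successively at vectors $\gamma_1,\dots,\gamma_t$ that are nonnegative combinations of bricks.
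The sequence is \emph{maximal green} if the final basis consists of the negatives of the bricks.
In physics, such sequences describe the BPS spectra of finite chambers.
The product $\mathbb{E}(X_{\gamma_1})\cdots\mathbb{E}(X_{\gamma_t})$ is the same for all maximal green sequences~\cite{Keller}.

\begin{DEF}[\cite{KS,CNV,CS}]
The \emph{Kontsevich--Soibelman operator} is $\mathcal{O}=\mathcal{S}\bar{\mathcal{S}}$, where
\[
\mathcal{S}=\mathbb{E}(X_{\gamma_1})\cdots\mathbb{E}(X_{\gamma_t}),\qquad
\bar{\mathcal{S}}=\mathbb{E}(X_{-\gamma_1})\cdots\mathbb{E}(X_{-\gamma_t}).
\]
Let $\Gamma_0$ be the radical of the skew form on $\Gamma$.
To form $\Tr\mathcal{O}$, expand $\mathcal{S}$ and $\bar{\mathcal{S}}$ in the $X_\gamma$, multiply, and keep the terms $X_f$ with $f\in\Gamma_0$.
These central elements are the flavor variables.
\end{DEF}

Maximal green sequences for these quivers are known; see~\cite{Keller,SW}.
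We need the vectors of one such sequence explicitly.

\begin{LEM}\label{green}
The $\gamma_\sigma$, in lexicographic order, form a maximal green sequence.
Hence $\mathcal{S}=\sum_pS_\bi(p)X_p$ and $\bar{\mathcal{S}}=\sum_pS_\bi(p)X_{-p}$.
\end{LEM}

\begin{proof}
Fix a letter and number its occurrences $1,\dots,L$.
Write $[x,y]$ for the vector of the chord that joins occurrences $x$ and $y$.
We claim that when $[a,y]$ is the next chord of this letter to be used, the basis vectors belonging to this letter are
\begin{gather*}
-[x,x+1]\ \ (x\leq a-2),\qquad -[a-1,L],\qquad -[a,y-1],\\
[a,y],\qquad [x,x+1]\ \ (a<x<L,\ x\neq y-1).
\end{gather*}
Here $-[a-1,L]$ is omitted if $a=1$, and $-[a,y-1]$ is omitted if $y=a+1$.
We also claim that after its last chord, they are the negatives of its bricks.

This is true at the start.
Suppose it holds for all letters, and let $\sigma$ be the next chord.
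Every other basis vector $\gamma'$ is either $\gamma_\tau$ with $\tau>\sigma$ or $-\gamma_\tau$ with $\tau<\sigma$.
In both cases $\langle\gamma',\gamma_\sigma\rangle=\sigma\cdot\tau$, by (\ref{skew}).
If $\tau$ belongs to another letter, this is at most $0$, and $\gamma'$ does not change.
For the letter of $\gamma_\sigma=[a,y]$, no chord in the list alternates with $\sigma$.
So only the chords that share an endpoint with $\sigma$ change:
\[
-[a,y-1]\mapsto[y-1,y],\qquad[y,y+1]\mapsto[a,y+1],
\]
and, if $y=L$, also $-[a-1,L]\mapsto-[a-1,a]$.
Together with $[a,y]\mapsto-[a,y]$, this gives the next list and proves the claim.
Expanding the ordered product of the $\mathbb{E}(X_{\pm\gamma_\sigma})$ by (\ref{skew}) gives (\ref{S}).
\end{proof}

\begin{LEM}\label{radical}
The map $\mu\mapsto f(\mu)$ is a bijection from $\{\mu\in P\mid w\mu=\mu\}$ to $\Gamma_0$.
\end{LEM}

\begin{proof}
For any $\mu\in P$, the vector $f=f(\mu)$ is determined by the recursion
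\[
f_j=\Bigl(\alpha_{i_j},\ \mu-\sum_{j'>j}f_{j'}\alpha_{i_{j'}}\Bigr).
\]
We have $w\mu=\mu-\sum_jf_j\alpha_{i_j}$, so $f(\mu)\in\Gamma$ exactly when $w\mu=\mu$.
On the other hand, every $f\in\Gamma$ satisfies
\[
-\langle\varepsilon_j,f\rangle=f_j+\Bigl(\alpha_{i_j},\sum_{j'>j}f_{j'}\alpha_{i_{j'}}\Bigr).
\]
It lies in $\Gamma_0$ exactly when this integer depends only on the letter $i_j$.
In that case the integer is $(\alpha_{i_j},\mu)$ for a unique $\mu\in P$, which is the recursion above.
\end{proof}

\begin{THM}\label{CSthm}
Let $\g$ be simply laced.
\begin{enumerate}
\item For the quiver $\mathcal{Q}_\bi$, every coefficient of $\Tr\mathcal{O}$ converges $q$-adically, and
\[
(q)_\infty^\ell\Tr\mathcal{O}=\sum_{\mu\in P,\ w\mu=\mu}I_\bi(\mu)\,X_{f(\mu)}.
\]
For the quiver of type $(\g,A_{k-1})$, the series $I_\bi(\mu)$ is given by (\ref{coxeter}).
\item If $\gcd(h,k)=1$, then for the quiver of type $(\g,A_{k-1})$,
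\[
(q)_\infty^{r(k-1)}\Tr\mathcal{O}=\prod_{i=1}^r\prod_{j=1}^{k-1}\frac1{(q^{e_i+j};q^{h+k})_\infty}.
\]
\end{enumerate}
\end{THM}

\begin{proof}
By Lemma~\ref{green}, the coefficient of $X_f$ in $\Tr\mathcal{O}$ is $\sum_pS_\bi(p)S_\bi(p-f)$.
So (1) follows from Lemma~\ref{radical} and Theorem~\ref{main}.

In (2), the $k$-th power of a Coxeter element fixes no nonzero weight.
The left-hand side is therefore $I_\bi(0)/(q)_\infty^r$.
The number of positive roots of height $j$ is the number of $i$ with $e_i\geq j$.
Put $n=h+k$.
Theorem~\ref{product} then shows that $I_\bi(0)/(q)_\infty^r=\prod_{j=1}^{n-1}(q^j;q^n)_\infty^{-a_j}$, where
\[
\sum_ja_jx^j=\sum_{i=1}^r\frac{x^{e_i+1}-x^{n-e_i}}{1-x}=\sum_{i=1}^r\frac{x^{e_i+1}-x^{e_i+k}}{1-x}.
\]
The last step uses the symmetry $e\mapsto h-e$ of the exponents.
\end{proof}

By~\cite{FKW}, $I_\bi(0)/(q)_\infty^r$ is the vacuum character of $W_\g(h,h+k)$, normalized to begin with $1$.
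Thus part (2) for $\g=\mathfrak{sl}_N$ is the identity conjectured in~\cite{CS}.
For $\g=\mathfrak{sl}_N$ and $k$ divisible by $N$, the sum (\ref{coxeter}) is, up to normalization, the expression for the Schur index proposed by Buican and Nishinaka~\cite{BN}.

\begin{EX}
Suppose that the underlying graph of $\mathcal{Q}_\bi$ is a tree $G$.
Order the bricks so that all arrows point forward.
This is a maximal green sequence, and it turns $\sum_pS_\bi(p)^2$ into the positive sum
\[
F_G=\sum_{n_a\geq0\ (a\in G)}\frac{q^{\sum_an_a+\sum_{\text{edges }ab}n_an_b}}{\prod_a(q)_{n_a}^2}.
\]
For $\mathfrak{sl}_3$, the words $1^32\,1^32$ and $1^52\,1^32$ give the trees $E_6$ and $E_8$.
As braids, they are conjugate to $(12)^4$ and $(12)^5$.
Therefore
\begin{align*}
F_{E_6}&=\frac1{(q)_\infty^6\,(q^2,q^3,q^3,q^4,q^4,q^5;q^7)_\infty},\\
F_{E_8}&=\frac1{(q)_\infty^8\,(q^2,q^3,q^3,q^4,q^4,q^5,q^5,q^6;q^8)_\infty}.
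\end{align*}
\end{EX}

Our method reaches only the minimal models with $h$ as one of their two parameters.
The limits in~\cite{Kanade} also include the other $W_N$ minimal models.

\begin{QUE}
Is there an analogue of Theorem~\ref{main} that gives a multisum for the vacuum character of $W_\g(a,b)$, for all coprime $a,b>h$?
\end{QUE}

\end{document}
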